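\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\oB}{\overline{B}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Brownian motion and Gromov hyperbolic domains]{Brownian motion and the boundary Harnack principle characterize Gromov hyperbolic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Gromov hyperbolic domain, quasihyperbolic geodesic, separation property, conditioned Brownian motion, boundary Harnack principle, Martin boundary}

\begin{abstract}
We prove a probabilistic counterpart of the theorems of Gehring--Hayman and Pommerenke, together with its converse. In a Gromov hyperbolic domain of $\R^n$, Brownian motion conditioned to travel from $x$ to $y$ misses the quasihyperbolic ball of radius $t$ about a given point of the geodesic from $x$ to $y$ with probability at most $\exp(-e^{ct})$. For $n\ge3$, any uniform decay of this probability forces hyperbolicity. We also show that, for all $n\geq 2$, a domain is Gromov hyperbolic if and only if it satisfies a scale-invariant boundary Harnack principle. As an application, the Martin boundary of every Greenian Gromov hyperbolic domain is its Gromov boundary. No capacity density condition, Hardy inequality or John condition is assumed, and the results hold for all symmetric uniformly elliptic operators in divergence form.
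\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec-1}

Throughout, $G\subsetneq\R^n$ $(n\ge2)$ is a domain, $d(x)=\dist(x,\partial G)$, and $k$ is the quasihyperbolic metric, with length element $|dx|/d(x)$. The domain is \emph{Gromov hyperbolic} if $(G,k)$ is $\delta$-hyperbolic for some $\delta$. Bonk, Heinonen and Koskela \cite{BHK} developed this class as a higher dimensional substitute for simply connected plane domains. It contains the inner uniform domains and is invariant under quasiconformal mappings.

Geodesics in these domains behave as they do in the plane. Up to a constant factor they minimize Euclidean length \cite{BHK,BB}, as in the theorem of Gehring and Hayman \cite{GH}. Zhou, Rasila and Guan \cite{ZRG} proved the same for Euclidean diameter, extending a theorem of Pommerenke. We shall use a third property, called separation.

\begin{thm}$($\cite[Theorem 0.1]{BB}$)$\label{sep}
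If $G$ is $\delta$-hyperbolic, there is $M=M(n,\delta)\ge1$ such that, whenever $w$ lies on a quasihyperbolic geodesic from $x$ to $y$, every curve in $G$ from $x$ to $y$ meets the Euclidean ball $\oB(w,Md(w))$.
\end{thm}

Balogh and Buckley \cite{BB} showed that separation and the length inequality together characterize hyperbolicity; see \cite{GHW} for a recent refinement.

In the plane, such inequalities reflect the fact that a simply connected domain has the potential theory of a disk. This raises a more basic question: do the Gromov hyperbolic domains of $\R^n$ have the potential theory of a ball, and are they the only ones that do? The known answers to the first part need one of two additional hypotheses.
\begin{enumerate}
\item \emph{A thick complement.} Ancona's theory \cite{An87,An90} and its extension \cite{KL} require a coercive operator. For the Laplacian this amounts to Hardy's inequality in $G$. In \cite[Chapter 8]{BHK} the theory is applied under a capacity density condition.
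\item \emph{A thick interior.} With no condition on the complement, the scale-invariant boundary Harnack principle is known in uniform and inner uniform domains \cite{Ai01,ALM,An07}, also in very general ambient spaces \cite{LS,BM,Ch}.
\end{enumerate}
A Gromov hyperbolic domain need satisfy neither hypothesis: it may have both long tubes and polar pieces of boundary. The closest converse we know of is due to Aikawa \cite{Ai04}, who characterized uniformity and inner uniformity by boundary Harnack principles among John domains with the capacity density condition. We answer both parts of the question for arbitrary domains.

Fix $L=\operatorname{div}(\mathcal A\nabla)$, where $\mathcal A$ is a measurable symmetric matrix function on $\R^n$ with $\Lambda^{-1}I\le\mathcal A\le\Lambda I$. \emph{Harmonic} means $L$-harmonic, and $X$ is the associated diffusion; for $L=\frac12\Delta$ it is Brownian motion. We write $T_E$ for the entrance time of a closed set $E$, $\tau_V$ for the exit time of an open set $V$, and $\zeta=\tau_G$. Put
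$$W_y=\oB(y,d(y)/2),\qquad T_y=T_{W_y}.$$
Quasihyperbolic balls are denoted by $B_k$, and $[x,y]$ is any quasihyperbolic geodesic from $x$ to $y$. Define
$$\varepsilon_G(t)=\sup\,\PP_x\big(T_y<T_{\oB_k(z,t)}\ \big|\ T_y<\zeta\big),$$
where the supremum is over all geodesics $[x,y]$ and all $z\in[x,y]$. Our first theorem says that the geodesic, besides being almost the shortest route, is the route that the conditioned diffusion takes.

\begin{thm}\label{thm-1}
Let $G\subsetneq\R^n$ be a domain.
\begin{enumerate}
\item If $G$ is $\delta$-hyperbolic, then $\varepsilon_G(t)\le\exp(-e^{ct})$ for all $t\ge t_0$, where $c,t_0>0$ depend only on $n,\Lambda,\delta$.
\item If $n\ge3$ and $\varepsilon_G(t)\to0$ as $t\to\infty$, then $G$ is Gromov hyperbolic.
\item If $n=2$ and $t^{-1}\log\varepsilon_G(t)\to-\infty$ as $t\to\infty$, then $G$ is Gromov hyperbolic.
\end{enumerate}
In (2) and (3), $\delta$ depends only on $n$, $\Lambda$ and the rate of convergence.
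\end{thm}

\begin{rem}
The double exponential in (1) is the correct order. In a half-space, the two points of a geodesic at distance $t+2$ from $z$ are joined by a hyperbolic semicircle of length $\pi\sinh(t+2)$, so \eqref{tube} below gives $\varepsilon_G(t)\ge\exp(-Ce^t)$. We do not know whether the rate in (3) can be omitted.
\end{rem}

\subsection{The boundary Harnack principle and the Martin boundary}
For an open set $U\subset G$, let $\HH(U)$ be the class of positive harmonic functions $u$ in $U$ that \emph{vanish on $\partial G$}. This means that for every open $V\subset G$ with $\overline V\cap G\subset U$,
\begin{equation}\label{van}
u(x)=\EE_x\big[u(X_{\tau_V});\,\tau_V<\zeta\big],\qquad x\in V.
\end{equation}
In other words, $u$ solves the Dirichlet problem in $V$ with data $u$ on $\partial V\cap G$ and $0$ on the rest of the boundary, including $\infty$. Green functions with pole outside $U$ are examples. No boundary regularity is involved.

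With $(x|y)_o=\frac12(k(o,x)+k(o,y)-k(x,y))$, set
$$U_s(o,\xi)=\{x\in G:(x|\xi)_o>s\},\qquad o,\xi\in G,\ s\ge0.$$
These sets are defined in every domain. In a hyperbolic one they play the role of balls in a visual metric.

\begin{defn}
The domain $G$ satisfies the \emph{boundary Harnack principle} with constants $h,C_0\ge1$ if for all $o,\xi\in G$, $s\ge0$ and $u,v\in\HH(U_s(o,\xi))$,
$$\frac{u(x)}{v(x)}\le C_0\,\frac{u(y)}{v(y)}\qquad\text{for all }x,y\in U_{s+h}(o,\xi).$$
\end{defn}

\begin{thm}\label{thm-2}
A domain $G\subsetneq\R^n$, $n\ge2$, is $\delta$-hyperbolic if and only if it satisfies the boundary Harnack principle. The constants $\delta$ and $(h,C_0)$ depend only on each other, $n$ and $\Lambda$.
\end{thm}

In particular, this principle holds for one operator $L$ if and only if it holds for all of them, and it is a quasiconformally invariant property of $G$.

Suppose that $G$ is Greenian, as it always is for $n\geq3$. Let $g$ be its Green function, fix $o\in G$, and put $K(x,y)=g(x,y)/g(o,y)$.

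\begin{thm}\label{thm-3}
Let $G$ be a Greenian $\delta$-hyperbolic domain. Then its Martin compactification is its Gromov compactification $G\cup\partial_\infty G$, and every Martin boundary point is minimal. There are constants $C,\alpha,h>0$, depending only on $n,\Lambda,\delta$, such that
\begin{equation}\label{holder}
\Big|\log\frac{K(x,y)}{K(x,y')}\Big|\le Ce^{-\alpha((y|y')_o-k(o,x))}\quad\text{if }(y|y')_o>k(o,x)+h.
\end{equation}
If $n\ge3$, $z\in[x,y]$ and $k(x,z),k(z,y)\ge1$, then
\begin{equation}\label{ancona}
C^{-1}g(x,y)\le d(z)^{n-2}g(x,z)g(z,y)\le Cg(x,y).
\end{equation}
\end{thm}

For the Laplacian in the plane, the identification of the two boundaries can also be obtained from the conformal uniformization theorems in \cite{BHK,KN} and the results listed under (2). That route is not available when $n\ge3$.

\begin{rem}
The proofs are organized around the following ideas.
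\begin{enumerate}
\item Separation takes the place of coercivity. We show that a path which goes around $B_k(z,R)$ passes close, in the Euclidean sense, to exponentially many Whitney balls inside $B_k(z,R)$. Each such passage is a fresh chance to hit that ball, whether or not any boundary is nearby. The passage from a superexponential bound of this kind to Ancona's inequalities goes back to Gou\"ezel and Lalley \cite{GL,Go}. Our two iterations are versions of the Carleson estimate and of the box argument \cite{BaBu,Ai01}.
\item The converse statements are reduced to Bonk's detour criterion \cite{Bo}. For Theorem \ref{thm-1}(2) we use a version of the Green metric (see \cite{BHM}) and a pigeonhole argument inspired by Papasoglu's theorem on thin bigons \cite{Pa}.
\end{enumerate}
\end{rem}

Section \ref{sec-2} collects preliminary facts, and Section \ref{sec-3} contains the main estimate for hyperbolic domains. Theorems \ref{thm-1}, \ref{thm-2} and \ref{thm-3} are proved in Sections \ref{sec-4}, \ref{sec-5} and \ref{sec-6}.

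\section{Preliminaries}\label{sec-2}

\subsection{The quasihyperbolic metric}
The space $(G,k)$ is proper and geodesic \cite[Proposition 2.8]{BHK}. We write $\ell_k$ for length in this space, and use the elementary estimates
$$k(x,y)\ge\log\Big(1+\frac{|x-y|}{\min\{d(x),d(y)\}}\Big)\ge\Big|\log\frac{d(x)}{d(y)}\Big|,\qquad W_x\subset\oB_k(x,\log2).$$
In particular, $k(x,y)\ge1$ implies $|x-y|>d(x)/2$. We call $x,y\in G$ \emph{$\lambda$-remote} if $|x-y|\ge\lambda\min\{d(x),d(y)\}$.

\begin{lem}\label{pack}
Let $\lambda,\ell\ge1$. If $k(a,b)$ exceeds a constant depending only on $n,\lambda,\ell$, then $[a,b]$ contains a point that is $\lambda$-remote from both $a$ and $b$ and has quasihyperbolic distance at least $\ell$ from both.
\end{lem}

\begin{proof}
A point $m$ that is not $\lambda$-remote from $a$ lies in $B(a,\lambda d(a))$ and satisfies $d(m)\ge d(a)/(\lambda+1)$. Two such points at quasihyperbolic distance at least $1$ are at Euclidean distance at least $d(a)/(2\lambda+2)$. So, among the points of $[a,b]$ at integer distances from $a$, at most $C(n,\lambda)$ fail to be $\lambda$-remote from $a$. The same holds for $b$.
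\end{proof}

\subsection{Gromov hyperbolicity}
The domain is $\delta$-hyperbolic if
$$(x|y)_z\ge\min\{(x|w)_z,(w|y)_z\}-\delta\qquad\text{for all }x,y,z,w\in G.$$
We always take $\delta\ge1$. In any domain, $(x|y)_z$ is $1$-Lipschitz in $x$ and does not decrease as $x$ moves away from $z$ along a geodesic issuing from $z$. Also $(x|o)_z+(x|z)_o=k(o,z)$.

In a $\delta$-hyperbolic domain, repeated bisection gives
\begin{equation}\label{chain1}
(x_0|x_N)_z\ge\min_{0\le j<N}(x_j|x_{j+1})_z-\delta\lceil\log_2N\rceil .
\end{equation}
Moreover, for $r\ge\delta$,
\begin{equation}\label{chain2}
(x_j|x_{j+1})_z\ge2^jr\ \ (0\le j<N)\quad\Longrightarrow\quad(x_0|x_N)_z\ge r-\delta .
\end{equation}
Indeed, by induction $(x_1|x_N)_z\ge2r-\delta\ge r$.

A \emph{$t$-detour} is a curve joining the end points of a geodesic and avoiding $B_k(z,t)$ for some point $z$ of that geodesic. The next lemma is a quantitative form of a criterion of Bonk \cite{Bo}.

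\begin{lem}\label{detour}
If there is no $t$-detour of quasihyperbolic length at most $24t$ for any $t\ge t_1$, then $G$ is $\delta$-hyperbolic with $\delta=\delta(t_1)$.
\end{lem}

\begin{proof}
Given a geodesic triangle with vertices $x,y,w$, let $t$ be the largest distance from a point of one side to the union of the other two. It suffices to show $t<t_1$; see \cite[III.H.1]{BH}. Suppose that $t>0$ is attained at $z\in[x,y]$. We construct a $t$-detour of length at most $24t$.

Let $x'\in[x,z]$ satisfy $k(x',z)=2t$, or put $x'=x$ if there is no such point. Join $x'$ to a nearest point $x''$ of $[x,w]\cup[w,y]$. This segment has length at most $t$ and avoids $B_k(z,t)$, and $k(x'',z)\le3t$. Define $y'$ and $y''$ in the same way. If $x''$ and $y''$ lie on the same side, the path through $x',x'',y'',y'$ has length at most $8t$.

Otherwise, follow the side containing $x''$ for length $7t$, in the direction $x\to w\to y$, stopping if the side ends. If we stop at $w$, continue to $y''$, a distance of at most $13t$, and then to $y'$. If we stop at $y$, continue along $[y,y']$, a distance of at most $10t$.

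In the remaining case we reach a point $e$ with $4t\le k(e,z)\le10t$. Join it to a point $e'$ of another side with $k(e,e')\le t$. If $e'$ is on the side containing $y''$, continue to $y''$, a distance of at most $14t$, and then to $y'$. If $e'\in[x,y]$, then $k(x,e')\ge k(x,z)+3t$ when $x''\in[x,w]$, and $k(y,e')\le k(y,z)-3t$ when $x''\in[w,y]$. Thus $e'\in[y',y]$, and we continue along $[e',y']$, a distance of at most $9t$.

Each of these paths joins $x'$ to $y'$, avoids $B_k(z,t)$, and has length at most $24t$.
\end{proof}

\subsection{Diffusions and hitting probabilities}
In this subsection $G$ is arbitrary and the constants depend only on $n$, $\Lambda$ and the parameters shown. The process $X$ is continuous and strong Markov \cite{St}, and positive harmonic functions satisfy Harnack's inequality \cite{Mo}. For $|y-w|\le R/2$, the Green function of $B(w,R)$ with pole $w$ is comparable to $|y-w|^{2-n}$ if $n\geq3$, and to $\log(R/|y-w|)$ if $n=2$ \cite{LSW,BiM}. By the maximum principle, for $0<r\le|y-w|\le R/2$,
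\begin{equation}\label{hit}
\PP_y\big(T_{\oB(w,r)}<\tau_{B(w,R)}\big)\asymp
\begin{cases}(r/|y-w|)^{n-2},&n\ge3,\\[1mm]
\dfrac{\log(R/|y-w|)}{\log(R/r)},&n=2.\end{cases}
\end{equation}

Let $\gamma$ be a curve in $G$ from $x$ to $y$, and let $\mathcal N$ be its open $1$-neighborhood in $(G,k)$. Choose points $w_i$ along $\gamma$ at quasihyperbolic spacing at most $1/100$. Applying Harnack's inequality, or \eqref{hit}, successively to the balls $\oB(w_i,d(w_i)/10)\subset W_{w_i}$, we find $\beta=\beta(n,\Lambda)$ such that
\begin{gather}
u(x)\le e^{\beta(\ell_k(\gamma)+1)}u(y)\quad\text{for $u>0$ harmonic in $\mathcal N$},\label{harn}\\
\PP_x(T_y<\tau_{\mathcal N})\ge e^{-\beta(\ell_k(\gamma)+1)}.\label{tube}
\end{gather}

By the strong Markov property, \eqref{van} remains true when $\tau_V$ is replaced by any stopping time $\sigma\le\tau_V$. For the same reason, the function
$$F(x,y)=\PP_x(T_y<\zeta)$$
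belongs, as a function of $x$, to $\HH(G\setminus W_y)$. Put
$$\rho(x,y)=-\log F(x,y),\qquad E(x,q,y)=\rho(x,q)+\rho(q,y)-\rho(x,y).$$

\begin{lem}\label{F}
Let $\ell\ge1$.
\begin{enumerate}
\item $0\le\rho(x,y)\le\beta(k(x,y)+1)$.
\item If $k(x,x'),k(y,y')\le\ell$, then $|\rho(x,y)-\rho(x',y')|\le C(\ell)$.
\item The $\PP_x$-probability of visiting $W_q$ and then $W_y$ before time $\zeta$ is at least $cF(x,q)F(q,y)$. In particular, $E\ge-C$.
\item The $\PP_x$-probability of visiting $\oB_k(z_1,\ell),\dots,\oB_k(z_m,\ell)$ in this order before time $\zeta$ is at most $C(\ell)^mF(x,z_1)\cdots F(z_{m-1},z_m)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from \eqref{tube}. For (2), the inequality $F(x,y')\ge F(x,y)\inf_{W_y}F(\cdot,y')$ and (1) handle the second variable. For the first variable, use (1) if $k(x,y)\le\ell+2$, and \eqref{harn} along $[x,x']$ otherwise. Next, the strong Markov property and (1) give $\PP_x(T_{\oB_k(z,\ell)}<\zeta)\le e^{\beta(\ell+1)}F(x,z)$. Parts (3) and (4) now follow from (2) and the strong Markov property.
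\end{proof}

The next two lemmas supply the decay needed in the converse statements.

\begin{lem}\label{decay}
Let $n\ge3$. Suppose that $F(x,y)\le C_1F(x,z)F(z,y)$ for all geodesics $[x,y]$ and all $z\in[x,y]$. Then $F(x,y)F(y,x)\to0$ as $k(x,y)\to\infty$, at a rate depending only on $n,\Lambda,C_1$.
\end{lem}

\begin{proof}
Given $\lambda\geq1$, if $k(x,y)$ is large, Lemma \ref{pack} gives $m\in[x,y]$ that is $\lambda$-remote from $x$. Letting $R\to\infty$ in \eqref{hit}, we see that one of $F(x,m)$ and $F(m,x)$ is at most $C\lambda^{2-n}$. Hence
$$F(x,y)F(y,x)\le C_1^2F(x,m)F(m,x)\le CC_1^2\lambda^{2-n}.\qedhere$$
\end{proof}

\begin{lem}\label{escape}
Let $n=2$, $\ell\geq1$ and $\epsilon>0$. There is $\lambda=\lambda(\Lambda,\ell,\epsilon)$ such that $\PP_q(T_y<T_x)\le\epsilon$ whenever $x,y$ are $\lambda$-remote and $k(q,x)\le\ell$.
\end{lem}

\begin{proof}
By scaling, let $d(x)=1$. Then $|q-x|\le e^\ell$ and $d(q)\ge e^{-\ell}$. For $s\ge1$, \eqref{hit} shows that from any point of $\oB(x,s)$ the process hits $W_x$ before leaving $B(x,2s^2)$ with probability at least $c$. Iterating, we find $s=s(\Lambda,\ell,\epsilon)\ge e^\ell$ with $\PP_q(\tau_{B(x,s)}<T_x)\le\epsilon/2$.

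If $|x-y|>2s+1$, then $W_y$ misses $\oB(x,s)$, because $d(y)\le1+|x-y|$, and we are done. Otherwise, for large $\lambda$, we have $d(y)\le(2s+1)/\lambda$ and $|q-y|\ge d(q)-d(y)\ge e^{-\ell}/2$. Since $B(x,s)\subset B(y,3s+1)$, \eqref{hit} with $R=6s+2$ gives
$$\PP_q(T_y<\tau_{B(x,s)})\le C\,\frac{\log(2Re^\ell)}{\log\lambda}.$$
This is at most $\epsilon/2$ for large $\lambda$.
\end{proof}

\section{Diffusions in Gromov hyperbolic domains}\label{sec-3}

In this section $G$ is $\delta$-hyperbolic, $z\in G$ is fixed, $M$ is the constant of Theorem \ref{sep}, and all constants depend only on $n,\Lambda,\delta$.

\begin{lem}\label{gates}
Let $R\ge20\delta$, and let $\gamma$ be a curve in $G\setminus B_k(z,R)$ whose end points satisfy $(x|y)_z\le R/4$. Then there are at least $2^{R/(4\delta)-1}-1$ points $w_i\in\oB_k(z,R-1)$, at mutual quasihyperbolic distances greater than $1$, such that $\gamma$ meets every $\oB(w_i,Md(w_i))$.
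\end{lem}

\begin{proof}
Put $x_0=x$. Let $x_{i+1}$ be the last point of $\gamma$ with $(x_i|x_{i+1})_z\ge R/2$, and stop on reaching the end $x_N=y$ of the curve. At each step but the last, continuity gives $(x_i|x_{i+1})_z=R/2$, so that $k(x_i,x_{i+1})\ge R$. Thus the construction terminates, by uniform continuity of $\gamma$. By the choice of last points,
\begin{equation}\label{apart}
(x_i|x_j)_z\le R/2\qquad(0\le i<j\le N-1).
\end{equation}
By \eqref{chain1}, $R/4\ge R/2-\delta(\log_2N+1)$, that is, $N\ge2^{R/(4\delta)-1}$.

For $0\le i\le N-2$ we have $k(x_i,x_{i+1})=k(z,x_i)+k(z,x_{i+1})-R\ge k(z,x_i)$. So there is $w_i\in[x_i,x_{i+1}]$ with $k(x_i,w_i)=k(z,x_i)-3R/4$. Then $k(z,w_i)\ge3R/4$, and direct computation gives
$$(x_i|w_i)_z=\frac{k(z,w_i)}2+\frac{3R}8\ge\frac{3R}4,\qquad(w_i|x_{i+1})_z=\frac{k(z,w_i)}2+\frac R8.$$
The smaller of these is at most $R/2+\delta$. Hence $k(z,w_i)\le3R/4+2\delta\le R-1$.

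If $i<j$ and $k(w_i,w_j)\le1$, then $(x_i|w_j)_z\ge3R/4-1$. It follows that $(x_i|x_j)_z\ge3R/4-1-\delta>R/2$, contrary to \eqref{apart}. Finally, by Theorem \ref{sep}, the part of $\gamma$ between $x_i$ and $x_{i+1}$ meets $\oB(w_i,Md(w_i))$.
\end{proof}

For $x\in G$ with $k(z,x)>R$, define
\begin{gather*}
N(x,R)=\{y\in G:(x|y)_z\ge R/4\},\\
\sigma(x,R)=\zeta\wedge\inf\{t<\zeta:\ k(z,X_t)\le R\ \text{ or }\ (x|X_t)_z\le R/4\}.
\end{gather*}
Under $\PP_x$ the process stays in $N(x,R)$ before time $\sigma=\sigma(x,R)$, and $X_\sigma\in N(x,R)$ if $\sigma<\zeta$.

\begin{lem}\label{cross}
There are $R_0\ge20\delta$ and $c_1>0$ such that, for $R\ge R_0$, $k(z,x)>R$ and $\sigma=\sigma(x,R)$,
$$\PP_x\big(\sigma<\zeta,\ k(z,X_\sigma)>R\big)\le\eta(R):=\exp(-e^{c_1R}).$$
\end{lem}

\begin{proof}
For $r\in\{2^md(z):m\in\mathbb Z\}$, let
$$A_r=\{w\in\oB_k(z,R-1):r\le d(w)\le2r\}.$$
Since $|\log(d(w)/d(z))|\le k(z,w)$, at most $3R$ of these compact sets suffice to cover $\oB_k(z,R-1)$. Fix one of them, and let $\Gamma_r$ be its closed Euclidean $2Mr$-neighborhood.

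Let $\theta_1$ be the entrance time of $\Gamma_r$. Inductively, let $\theta_l'$ be the first exit time of $B(X_{\theta_l},6Mr)$ after $\theta_l$, and let $\theta_{l+1}$ be the first time from $\theta_l'$ on at which $X\in\Gamma_r$. These times refer to the process in $\R^n$, without killing. Every $q\in\Gamma_r$ is within $2Mr$ of some $w\in A_r$, and
$$\oB(w,r/2)\subset W_w\subset B_k(z,R),\qquad B(w,4Mr)\subset B(q,6Mr).$$
By \eqref{hit}, during each interval $[\theta_l,\theta_l']$ the process hits $\oB_k(z,R)$ with conditional probability at least some $c_0\in(0,1)$. Therefore
\begin{equation}\label{trials}
\PP_x\big(\theta_l'<T_{\oB_k(z,R)}\big)\le(1-c_0)^l.
\end{equation}

On the event in the lemma, Lemma \ref{gates} applies to the path up to time $\sigma$. One of the chosen sets $A_r$ contains at least
$$N'=\frac{2^{R/(4\delta)-1}-1}{3R}$$
of the points $w_i$, and their mutual Euclidean distances exceed $r/2$. Each of them is within $2Mr$ of a point $X_s\in\Gamma_r$ with $s\le\sigma$. Such a time $s$ lies in some $[\theta_l,\theta_l']$, so that $w_i\in\oB(X_{\theta_l},8Mr)$ and $\theta_l\le\sigma$. By comparing volumes, one such ball contains at most $(33M)^n$ of the points. Hence $\theta_l\le\sigma$ for some $l\ge N'(33M)^{-n}$, and then $\theta_{l-1}'\le\sigma<T_{\oB_k(z,R)}$.

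By \eqref{trials}, the event has probability at most $3R(1-c_0)^{N'(33M)^{-n}-1}$. This is at most $\eta(R)$ for suitable $c_1$ and $R_0$.
\end{proof}

We can now prove the main estimate. For $o\in G$ and $a>0$, put
$$S_a=S_a(o,z)=\{q\in G:(q|o)_z<a\}.$$

\begin{prop}\label{main}
There are $t_0,c>0$ with the following property. Let $o,z\in G$, $V=S_{4\delta}$ and $u\in\HH(S_{6\delta})$. If $(p|o)_z\le\delta$ and $t\ge t_0$, then
$$\EE_p\big[u(X_{\tau_V});\ \tau_V<\zeta\wedge T_{\oB_k(z,t)}\big]\le\exp(-e^{ct})\,u(p).$$
\end{prop}

\begin{proof}
Normalize $u(z)=1$. If $q\in\overline V\cap G$, the $1$-neighborhood of $[z,q]$ lies in $S_{6\delta}$. So \eqref{harn} gives
\begin{equation}\label{two}
e^{-\beta(k(z,q)+1)}\le u(q)\le e^{\beta(k(z,q)+1)},\qquad q\in\overline V\cap G.
\end{equation}
Let $f(x)$, for $x\in\overline V\cap G$, be the expectation of $u(X_{\tau_V})$ under $\PP_x$ on the event that $\tau_V<\zeta$ and the path up to time $\tau_V$ stays in a prescribed set. Then $f\le u$. If $k(z,x)>R\geq R_0$ and $N(x,R)\subset V$, then $\sigma=\sigma(x,R)\le\tau_V$. The strong Markov property and Lemma \ref{cross} then give
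\begin{equation}\label{step}
f(x)\le\EE_x\big[f(X_\sigma);\ \sigma<\zeta,\ k(z,X_\sigma)=R\big]+\eta(R)\sup_{N(x,R)}f.
\end{equation}

\smallskip
\emph{Step 1: $u\le C_1$ on $\Sigma=\{q:(q|o)_z\le2\delta\}$.}
Take the prescribed set to be $\oB_k(z,m)$, and call the resulting function $f_m$. It is bounded by \eqref{two}, and $f_m\uparrow u$ as $m\to\infty$ by \eqref{van}. Put
$$R_j=2^jR_0,\qquad Y_0=\Sigma,\qquad Y_{j+1}=\bigcup_{x\in Y_j}N(x,R_j).$$
If $y\in Y_j$ with $j\ge1$, then \eqref{chain2} gives $x_0\in\Sigma$ with $(x_0|y)_z\ge R_0/4-\delta\ge4\delta$. Since $\min\{(x_0|y)_z,(y|o)_z\}\le3\delta$, we get $(y|o)_z\le3\delta$. So every $Y_j$ lies in $V$.

Let $M_j=\sup_{Y_j}f_m$, with $\sup\emptyset=0$. Use \eqref{two} at the points of $Y_j\cap\oB_k(z,R_j)$, and \eqref{step} with \eqref{two} at the other points of $Y_j$. This gives
$$M_j\le e^{\beta(R_j+1)}+\eta(R_j)M_{j+1}.$$
The sequence $(M_j)$ is bounded and $\eta(R_j)\to0$, so iteration yields
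$$M_0\le e^{\beta(R_0+1)}+\sum_{j\ge0}\eta(R_j)e^{\beta(2R_j+1)}=:C_1<\infty .$$
The bound is independent of $m$, which proves the claim.

\smallskip
\emph{Step 2.} Let $t\ge R_0$, and take the prescribed set to be $G\setminus\oB_k(z,t)$. Then $f(p)$ is the quantity to be estimated, and $f=0$ on $\oB_k(z,t)$. We may therefore assume that $r_J<k(z,p)\le r_{J+1}$ for some $J\ge0$, where $r_j=2^jt$. Put $Z_{J+1}=\{p\}$ and, for $j=J,\dots,0$,
$$Z_j=\{y:k(z,y)=r_j\}\cap\bigcup_{x\in Z_{j+1}}N(x,r_j).$$
Let $x\in Z_{j+1}$ and $y\in N(x,r_j)$. Applying \eqref{chain2} to a chain from $y$ to $p$, we get $(y|p)_z\ge r_j/4-\delta\ge4\delta$. Since $(p|o)_z\le\delta$, it follows that $(y|o)_z\le2\delta$. Thus $N(x,r_j)\subset\Sigma\subset V$.

Let $Q_j=\sup_{Z_j}f/u$. For $x\in Z_{j+1}$ and $\sigma=\sigma(x,r_j)$, we combine \eqref{step}, Step 1, \eqref{van} and \eqref{two}:
\begin{align*}
f(x)&\le Q_j\,\EE_x[u(X_\sigma);\sigma<\zeta]+C_1\eta(r_j)\\
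&\le\big(Q_j+C_1\eta(r_j)e^{\beta(2r_j+1)}\big)u(x).
\end{align*}
Since $Q_0=0$, we conclude that
$$\frac{f(p)}{u(p)}\le C_1\sum_{j\ge0}\eta(2^jt)\,e^{\beta(2^{j+1}t+1)}.$$
For large $t$ the right side is at most $\exp(-e^{c_1t/2})$.
\end{proof}

\section{Proof of Theorem \ref{thm-1}}\label{sec-4}

\subsection*{Proof of Statement (1)}
Let $z\in[x,y]$ and $t\ge\max\{t_0,6\delta+2\}$. If $k(z,y)<6\delta+1$, then $W_y\subset\oB_k(z,t)$, and the probability in question is zero. Otherwise $W_y$ misses $S_{6\delta}(y,z)$, so that $u=F(\cdot,y)\in\HH(S_{6\delta}(y,z))$. Also $(x|y)_z=0$. With $V=S_{4\delta}(y,z)$ we have $\tau_V\le T_y$, and therefore
$$\PP_x\big(T_y<\zeta\wedge T_{\oB_k(z,t)}\big)\le\EE_x\big[u(X_{\tau_V});\ \tau_V<\zeta\wedge T_{\oB_k(z,t)}\big].$$
By Proposition \ref{main}, this is at most $\exp(-e^{ct})F(x,y)$. \qed

\subsection*{Proof of Statement (2)}
Here constants may depend on $n$, $\Lambda$ and the rate at which $\varepsilon_G$ tends to zero. Choose $t\geq1$ with $\varepsilon_G(t)\le1/2$. For $z\in[x,y]$, Lemma \ref{F}(4) gives
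\begin{equation}\label{mult}
F(x,y)\le2\,\PP_x\big(T_{\oB_k(z,t)}\le T_y<\zeta\big)\le CF(x,z)F(z,y).
\end{equation}
Together with Lemma \ref{F}(3), this provides $C_2$ such that
\begin{equation}\label{excess}
E\ge-C_2\ \text{ everywhere},\qquad E(x,z,y)\le C_2\ \text{ for }z\in[x,y].
\end{equation}

\smallskip
\emph{Step 1: for each $A\geq0$ there is $D(A)$ such that $E(x,q,y)\le A$ implies $\dist_k(q,[x,y])\le D(A)$, for every geodesic $[x,y]$.}

By Lemma \ref{F}(3), the event of visiting $W_q$ and then $W_y$ before time $\zeta$ has $\PP_x$-probability at least $ce^{-A}F(x,y)$. Choose $t\geq1$ with $\varepsilon_G(t)\le ce^{-A}/2$, and let $z\in[x,y]$. With probability at least $\frac12ce^{-A}F(x,y)$, this event occurs and $T_{\oB_k(z,t)}\le T_y$. The process then visits the $t$-balls about the three points in the order $z,q,y$ or in the order $q,z,y$. By Lemma \ref{F}(4), for some $A'=A'(A)\ge A$, at least one of
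\begin{align*}
\rho(x,z)+\rho(z,q)+\rho(q,y)&\le\rho(x,y)+A',\\
\rho(x,q)+\rho(q,z)+\rho(z,y)&\le\rho(x,y)+A'
\end{align*}
holds. The first holds for $z=x$ and the second for $z=y$. So they hold at two points of $[x,y]$ at distance at most $1$ from each other. By Lemma \ref{F}(2), after increasing $A'$, both hold at the same point $z$. Adding them and using \eqref{excess}, we get
$$\rho(z,q)+\rho(q,z)\le2A'+2C_2.$$
By \eqref{mult} and Lemma \ref{decay}, this bounds $k(z,q)$, and the claim follows.

Combining Step 1 with \eqref{excess} and Lemma \ref{F}(2), we obtain for each $\ell\geq1$ a number $D^*(\ell)\ge1$ such that
\begin{equation}\label{fellow}
k(x,x')\le\ell\quad\Longrightarrow\quad\dist_k(q,[x',y])\le D^*(\ell)\ \text{ for all }q\in[x,y].
\end{equation}

\smallskip
\emph{Step 2: there is $D_1\geq1$, independent of $\ell$, such that $D^*(\ell)$ in \eqref{fellow} may be replaced by $D_1$ for all $q$ with $k(x,q)\ge R(\ell)$, where $R(\ell)$ is a suitable constant.}

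Write $\gamma=[x,y]$, $\gamma'=[x',y]$ and $D=D^*(\ell)$. For each $p\in\gamma$ fix $p^*\in\gamma'$ with $k(p,p^*)\le D$. For a subarc $I$ of $\gamma$ running from $a$ to $b$ in the direction of $y$, set $\kappa(I)=E(a,b^*,y)$. By \eqref{excess} and Lemma \ref{F}(2), the values of $\kappa$ lie in an interval of length less than some integer $N=N(\ell)$.

Put $R(\ell)=3^{N+1}D$. We may assume that $\gamma$ is at least this long. Start with its initial subarc $I$ of length $R(\ell)$. Whenever the first or the last third $J$ of $I$ satisfies $\kappa(J)>\kappa(I)+1$, replace $I$ by $J$. This happens fewer than $N$ times. We end with an arc $I=\gamma[p_1,p_4]$, trisected by $p_2$ and $p_3$, whose thirds have length at least $D$ and for which
$$\kappa(\gamma[p_1,p_2])\le\kappa(I)+1,\qquad\kappa(\gamma[p_3,p_4])\le\kappa(I)+1.$$
Let $w=p_4^*$. Since $k(p_2,p_4)\ge2D$, the point $w$ lies on $\gamma'[p_2^*,y]$. So \eqref{excess} gives $\rho(p_2^*,w)\le\rho(p_2^*,y)-\rho(w,y)+C_2$, whence
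$$E(p_1,p_2^*,w)\le\kappa(\gamma[p_1,p_2])-\kappa(I)+C_2\le1+C_2.$$
For $p\in\gamma[p_1,p_3]$, three applications of \eqref{excess} give
\begin{align*}
\rho(p_1,p)+\rho(p,w)&\le\rho(p_1,p)+\rho(p,p_3)+\rho(p_3,w)+C_2\\
&\le\rho(p_1,y)-\rho(p_3,y)+\rho(p_3,w)+3C_2,
\end{align*}
and hence
$$E(p_1,p,w)\le\kappa(\gamma[p_3,p_4])-\kappa(I)+3C_2\le1+3C_2.$$
Because $k(p_1,p_2^*)\le k(p_1,p_2)+D\le k(p_1,p_3)$, we can choose $p\in\gamma[p_1,p_3]$ with $k(p_1,p)=k(p_1,p_2^*)$. By Step 1, both $p$ and $p_2^*$ lie within $D_0=\max\{1,D(1+3C_2)\}$ of one geodesic $[p_1,w]$. They are equidistant from $p_1$, so $k(p,p_2^*)\le4D_0$. By \eqref{fellow}, $\gamma[p,y]$ lies within $D_1=D^*(4D_0)$ of $\gamma'$. As $k(x,p)\le R(\ell)$, the claim follows.

\smallskip
\emph{Step 3.} Let $\ell=100D_1$ and $t\ge\max\{4D_1,2R(\ell)\}$. Suppose that a curve from $x$ to $y$ of length at most $24t$ avoids $B_k(z,t)$, where $z\in[x,y]$. Choose points $x=x_0,\dots,x_m=y$ on it with $k(x_i,x_{i+1})\le\ell$ and $m\le24t/\ell+1$. Then $mD_1\le t/2$.

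Put $z_0=z$. If $i<m$, $z_i\in[x_i,y]$ and $k(z,z_i)\le iD_1$, then $k(x_i,z_i)\ge t/2\ge R(\ell)$. So Step 2 gives $z_{i+1}\in[x_{i+1},y]$ with $k(z_i,z_{i+1})\le D_1$. In the end $z_m=y$ and $k(z,y)\le t/2$, a contradiction. By Lemma \ref{detour}, $G$ is Gromov hyperbolic. \qed

\subsection*{Proof of Statement (3)}
If there is a $t$-detour of length at most $24t$, with $t>2$, then \eqref{tube} gives $\varepsilon_G(t-2)\ge e^{-\beta(24t+1)}$. By hypothesis this is impossible for large $t$, and Lemma \ref{detour} applies. \qed

\section{Proof of Theorem \ref{thm-2}}\label{sec-5}

\subsection*{Hyperbolicity implies the boundary Harnack principle}
Let $G$ be $\delta$-hyperbolic, put $h=12\delta$, and write $U_s=U_s(o,\xi)$. We may assume that $U_{s+h}\ne\emptyset$. Then $k(o,\xi)>s+h$, and we choose $z\in[o,\xi]$ with $k(o,z)=s+6\delta$.

If $q\in S_{6\delta}(o,z)$, then $(q|\xi)_o\ge(q|z)_o=k(o,z)-(q|o)_z>s$. So $S_{6\delta}\subset U_s$. If $p\in U_{s+h}$, then
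$$(p|z)_o\ge\min\{(p|\xi)_o,(z|\xi)_o\}-\delta=k(o,z)-\delta,$$
that is, $(p|o)_z\le\delta$.

Fix $t\ge t_0$ with $\exp(-e^{ct})\le1/2$, and let $V=S_{4\delta}$ and $T=T_{\oB_k(z,t)}$. Let $u\in\HH(U_s)$. Applying \eqref{van} at time $\tau_V\wedge T$ and using Proposition \ref{main}, we obtain
$$\tfrac12u(p)\le\EE_p\big[u(X_T);\ T\le\tau_V,\ T<\zeta\big]\le u(p).$$
On this event $X_T\in\overline V\cap\oB_k(z,t)$, so $u(X_T)\asymp u(z)$ by \eqref{two}. Hence
$$u(p)\asymp u(z)\,\PP_p(T\le\tau_V,\ T<\zeta),\qquad p\in U_{s+h},$$
with constants depending only on $n,\Lambda,\delta$. The last factor does not depend on $u$, which proves the principle. \qed

\begin{rem}
The proofs of this implication and of Theorem \ref{thm-1}(1) use only continuity of paths, the strong Markov property, Harnack's inequality, and the lower bound in \eqref{hit} for bounded $R/r$. By the Krylov--Safonov estimates \cite{KS}, they therefore apply also to uniformly elliptic operators $\sum a_{ij}\partial_i\partial_j$ with continuous coefficients.
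\end{rem}

\subsection*{The boundary Harnack principle implies hyperbolicity}
Assume the principle with constants $h,C_0$, and put $h'=h+2$. Constants now depend on $n,\Lambda,h,C_0$.

Let $\gamma$ be a geodesic from $o$ to $\xi$, parametrized by quasihyperbolic length, and let $r\geq0$. We say that $a=\gamma(r)$ \emph{screens $b$ from $p$} if
$$(b|\xi)_o\le r\qquad\text{and}\qquad(p|\xi)_o\ge r+h'.$$
In this case put $a^+=\gamma(r+h')$. The balls $W_a$ and $W_b$ miss $U_{r+1}(o,\xi)$, while $p,a^+\in U_{r+1+h}(o,\xi)$. Thus
\begin{equation}\label{screen}
u(p)\,v(a^+)\le C_0\,u(a^+)\,v(p)\qquad\text{for }u,v\in\HH\big(G\setminus(W_a\cup W_b)\big).
\end{equation}

\begin{lem}\label{layer}
For each $\ell\geq1$ there is $R(\ell)$ such that, if $a$ screens $b$ from $p$ and $k(b,p)\le\ell$, then $k(a,b)\le R(\ell)$.
\end{lem}

\begin{proof}
Suppose first that $n\ge3$. Taking $u=F(\cdot,b)$ and $v=F(\cdot,a)$ in \eqref{screen} and using Lemma \ref{F}(1),(2), we get
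\begin{equation}\label{screenF}
F(p,b)\le CF(p,a)F(a,b)\qquad\text{whenever $a$ screens $b$ from $p$.}
\end{equation}
If $z\in[x,y]$ and $k(x,z)\ge h'$, then $z$ screens $y$ from $x$, with $o=y$ and $\xi=x$. So $F(x,y)\le CF(x,z)F(z,y)$. When $k(x,z)<h'$, the same inequality follows from Lemma \ref{F}(1),(2). Hence Lemma \ref{decay} applies. If now $k(b,p)\le\ell$, then \eqref{screenF} and Lemma \ref{F}(1),(2) give $F(b,a)F(a,b)\ge c(\ell)>0$. This bounds $k(a,b)$.

Suppose next that $n=2$. For $k(a,b)\geq2$, put
$$\Phi(q;b,a)=\PP_q(T_b<T_a\wedge\zeta).$$
The set $G\setminus(W_a\cup W_b)$ is connected, and $u=\Phi(\cdot\,;b,a)$ and $v=\Phi(\cdot\,;a,b)$ are admissible in \eqref{screen}. We have $v\le1$. If $k(a,b)\ge h'+2$, then $v(a^+)\ge e^{-\beta(h'+1)}$ by \eqref{tube}. Hence
\begin{equation}\label{screenP}
\Phi(p;b,a)\le C\,\Phi(a^+;b,a)
\end{equation}
whenever $a$ screens $b$ from $p$ and $k(a,b)\ge h'+2$.

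We claim that $\Phi(q;b,a)\to0$ as $k(a,b)\to\infty$, uniformly for $k(q,a)\le h'$. Given $\epsilon>0$, take $\lambda=\lambda(\Lambda,h',\epsilon)$ from Lemma \ref{escape}. If $k(a,b)$ is large, Lemma \ref{pack} gives $m\in[b,a]$ that is $\lambda$-remote from $a$ and $b$ and at distance at least $2h'$ from both. Since $(q|a)_b\ge k(b,a)-h'\ge k(b,m)+h'$, the point $m$ screens $b$ from $q$, with $o=b$ and $\xi=a$. By \eqref{screenP} and Lemma \ref{escape},
\begin{align*}
\Phi(q;b,a)&\le\PP_q(T_m<T_a)+\Phi(q;b,m)\\
&\le\PP_q(T_m<T_a)+C\,\PP_{m^+}(T_b<T_m)\le(1+C)\epsilon.
\end{align*}
This proves the claim.

Finally, let $a$ screen $b$ from $p$, with $k(b,p)\le\ell$ and $k(a,b)\ge\ell+h'+2$. By \eqref{tube}, $\Phi(p;b,a)\ge e^{-\beta(\ell+1)}$. So $\Phi(a^+;b,a)\ge c(\ell)>0$ by \eqref{screenP}, and the claim bounds $k(a,b)$.
\end{proof}

To finish the proof, put $\ell=100h'$ and let $t>2\max\{h',R(\ell)\}$. Let $\gamma$ be a geodesic from $o$ to $\xi$, and let $\omega$ be a curve from $o$ to $\xi$ that avoids $B_k(\gamma(s),t)$. Then $k(o,\xi)\ge s+t$. Put
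$$N=\lfloor t/(2h')\rfloor\ge t/(4h'),\qquad r_j=s+jh'\quad(0\le j\le N).$$
Along $\omega$ the continuous function $(\cdot\,|\xi)_o$ runs from $0$ to $k(o,\xi)$. Let $b_j$ be the first point of $\omega$ at which it equals $r_j$. These points occur in order along $\omega$.

For $j<N$, the point $\gamma(r_j)$ screens $b_j$ from $b_{j+1}$, and $k(\gamma(r_j),b_j)\ge t/2>R(\ell)$. By Lemma \ref{layer}, $k(b_j,b_{j+1})>\ell$. Therefore $\ell_k(\omega)>N\ell\ge25t$, and $G$ is Gromov hyperbolic by Lemma \ref{detour}. \qed

\section{Proof of Theorem \ref{thm-3}}\label{sec-6}

Let $h,C_0$ be given by Theorem \ref{thm-2}; we may assume $C_0>1$.

\subsection*{The estimates}
Write $U_s=U_s(o,\xi)$, where $\xi\in G$. Suppose that $u,v\in\HH(U_s)$ and that $m_1\le u/v\le m_2$ in $U_s$. Apply the boundary Harnack principle to the pairs
$$(u-m_1v+\epsilon v,\ v)\qquad\text{and}\qquad(m_2v-u+\epsilon v,\ v),$$
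let $\epsilon\to0$, and add the two inequalities. We find that the oscillation of $u/v$ on $U_{s+h}$ is at most $\theta(m_2-m_1)$, where $\theta=(C_0-1)/(C_0+1)$. For arbitrary $u,v\in\HH(U_s)$, one application of the principle followed by iteration of this estimate gives
$$\operatorname*{osc}_{U_{s+jh}}\ \log(u/v)\le C_0\theta^{j-1},\qquad j\ge1.$$
Take $\xi=y$ and $s=k(o,x)$. Then $x,o\notin U_s$, so $g(x,\cdot)$ and $g(o,\cdot)$ belong to $\HH(U_s)$. Both $y$ and $y'$ lie in $U_{s'}$ whenever $s'<(y|y')_o$. This proves \eqref{holder}.

Let $n\geq3$. Comparison with the Green functions of $B(y,d(y))$ and of $\R^n$ shows that $g(\cdot,y)\asymp d(y)^{2-n}$ on $\partial W_y$. Hence $g(x,y)\asymp F(x,y)d(y)^{2-n}$ for $k(x,y)\ge1$. By Theorem \ref{thm-1}(1), \eqref{mult} and Lemma \ref{F}(3), $F(x,y)\asymp F(x,z)F(z,y)$ for $z\in[x,y]$. This proves \eqref{ancona}.

\subsection*{The Martin boundary}
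We use the standard extension of the Gromov product to $\partial_\infty G$ \cite[Section 5]{Va}. It satisfies the $\delta$-inequality, and $\limsup_i(x|y_i)_o\le(x|\xi)_o+\delta$ when $y_i\to\xi$.

By \eqref{holder}, each $K(x,\cdot)$ extends continuously to $\partial_\infty G$. By Harnack's inequality, each $K(\cdot,\xi)$ is a positive harmonic function, equal to $1$ at $o$. Since $G\cup\partial_\infty G$ is compact, it remains to prove that these functions are distinct and minimal. We first show that, for each $t\geq0$,
\begin{equation}\label{dom}
K(x,\xi)\le C(t)\,g(x,o)\qquad\text{whenever }\xi\in\partial_\infty G\text{ and }(x|\xi)_o\le t.
\end{equation}
Here $C(t)$ may depend on $G$, $L$ and $o$.

Let $y_i\to\xi$ and $s=t+2\delta$. For large $i$ we have $x\notin U_s(o,y_i)$, and there is $y'\in[o,y_i]$ with $k(o,y')=s+h+1$. Then $k(x,y')\ge1$, and the boundary Harnack principle gives
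$$K(x,y_i)\le C_0\,\frac{g(x,y')}{g(o,y')}.$$
The denominator is bounded below on the compact sphere $\{k(o,y')=s+h+1\}$. Moreover $g(x,y')\le C(t)g(x,o)$. This follows from \eqref{harn} along $[o,y']$ if $k(o,x)>s+h+3$, and from compactness otherwise. Letting $i\to\infty$ proves \eqref{dom}.

Recall that $g(\cdot,o)$ is a potential, so its only nonnegative harmonic minorant is $0$. Let $\xi\ne\xi'$. For every $x$,
$$\min\{(x|\xi)_o,(x|\xi')_o\}\le(\xi|\xi')_o+\delta<\infty.$$
If $K(\cdot,\xi)=K(\cdot,\xi')$, then \eqref{dom} would bound this function by a multiple of $g(\cdot,o)$ throughout $G$, which is impossible. So the two compactifications coincide.

Finally, by Martin's representation theorem (see \cite{An90}),
$$K(\cdot,\xi)=\int K(\cdot,\xi')\,d\mu(\xi')$$
for a probability measure $\mu$ carried by the minimal points. Let $Z\subset\partial_\infty G\setminus\{\xi\}$ be compact, let $t=\sup_{\xi'\in Z}(\xi|\xi')_o+\delta<\infty$, and put $u=\int_ZK(\cdot,\xi')\,d\mu(\xi')$. If $(x|\xi)_o\le t$, then $u(x)\le K(x,\xi)\le C(t)g(x,o)$. Otherwise $(x|\xi')_o\le t$ for all $\xi'\in Z$, and again $u(x)\le C(t)g(x,o)$. Hence $u=0$ and $\mu(Z)=0$. Thus $\mu$ is the point mass at $\xi$, and $\xi$ is minimal. \qed

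\end{document}
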